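# Matrix integrals at complex coupling: zero-free regions and genus expansions uniform in rank and volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every polynomial matrix integral over a classical compact group is zero-free in a complex polydisc whose radius is independent of the matrix size $N$. For local interactions the radius is also independent of the number of matrices. Throughout this polydisc the genus expansion holds to all orders, with an optimal factorial bound on the remainder. This answers a question of Collins, Guionnet and Maurel-Segala. It also shows that the strong-coupling series of lattice Yang–Mills theory converges uniformly in $N$ in the 't Hooft scaling, and gives an area law with all constants independent of $N$. For real Wishart, GOE and GUE multi-matrix models with any coercive polynomial interaction, we prove a zero-free sector and Borel–Le Roy summability, uniformly in $N$.

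## 1. Introduction

Redelmeier [R] writes each cumulant of traces of real Wishart matrices as a sum over connected surfaces, orientable or not, graded by Euler characteristic. Such formulas describe the free energy
$$N^{-2}\log \mathbb E\exp(zN\operatorname{Tr}P)$$
one Taylor coefficient at a time. To describe the integral itself at complex $z$, one must show that its zeros do not approach the origin as $N\to\infty$. The integrand oscillates, with cancellations of size $e^{-cN^2}$, so methods based on positivity or concentration of measure do not apply directly.

### 1.1 Previous results

**Compact groups.** Collins [Co] proved coefficientwise convergence of the free energy. Collins, Guionnet and Maurel-Segala [CGM] proved convergence for small real $z$ and real $\operatorname{Tr}P$. Their introduction leaves complex $z$ as an open question. Expansions to all orders for real unitary models are in [GN, Bu], and cumulants of fixed order of smooth statistics are treated in [CN]. Novak [No] settled the complex problem for two particular integrals, the unitary Harish-Chandra–Itzykson–Zuber (HCIZ) and Brézin–Gross–Witten (BGW) integrals.

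**Lattice gauge theory.** Let $\beta$ be the inverse coupling in the 't Hooft scaling. The cluster expansion of Osterwalder and Seiler [OS] requires $|\beta|\le c/N$. For small real $\beta$ independent of $N$, Chatterjee [Ch] found the large $N$ limit, and Shen, Zhu and Zhu [SZZ] proved a mass gap. Chatterjee and Jafarov [CJ] proved a $1/N$ expansion, in a range of $\beta$ that depends on the order.

Cao, Nissim and Sheffield proved two area laws. The first has a rate independent of $N$ but requires $|\beta|\le c/N$ [CNS1]. The second holds for $|\beta|\le c$, with a rate that decays with $N$ [CNS2]. Quantitative control in the 't Hooft regime is raised as a problem in the introduction of [CNS1].

**Gaussian models.** Multi-matrix expansions are known for real potentials [GM, PS, JNP]. The loop vertex expansion gives analyticity in the coupling, uniformly in $N$, for one matrix with a monomial interaction [Ri, GK, KRS].

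### 1.2 Compact groups

Let $N\ge2$, and let $G$ be $U(N)$, $SU(N)$, $O(N)$, $SO(N)$ or, for even $N$, $USp(N)$. Put $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Let $A^\dagger=A^T$ in the orthogonal cases and $A^\dagger=JA^TJ^{-1}$ in the symplectic case, so that $U^\dagger=U^{-1}$ on these groups. The operation $\dagger$ is not used in the unitary cases.

Let $E$ be a finite set, and let $(U_\nu)_{\nu\in E}$ be independent Haar elements of $G$. We form words from *variable letters* $U_\nu^{\pm1}$ and *constant letters*. The latter stand for deterministic complex matrices of operator norm at most $1$.

A *string* is a formal product $s=\operatorname{tr}w_1\cdots\operatorname{tr}w_r$ of traces of words. Its *degree* $|s|$ is its number of variable letters. It is *constant* if $|s|=0$. As a function on $G^E$, every string is bounded by $1$.

A finite family $(s_p)$ of nonconstant strings is *$D$-local* if each $s_p$ has degree at most $D$ and each variable occurs at most $D$ times in the whole family. For complex $z=(z_p)$, put $|z|=\max_p|z_p|$ and
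$$V=\sum_pz_ps_p,\qquad Z(z)=\mathbb E\,e^{N^2V},\qquad \langle f\rangle_z=\frac{\mathbb E[fe^{N^2V}]}{Z(z)}.$$

**Theorem 1.** For every $D\ge2$ there is $\varepsilon(D)>0$ such that the following holds for all $G$, $N$ and $E$, all $D$-local families, all strings $s$, and all $|z|\le\varepsilon(D)$.

(a) $Z(z)\ne0$, and $|\langle s\rangle_z|\le2\cdot6^{|s|}$.

(b) There are power series $\tau_j(s;z)$, all convergent on this polydisc, such that for every $m\ge0$,
$$\Big|\langle s\rangle_z-\sum_{j<m}\frac{\tau_j(s;z)}{N^j}\Big|\le12\cdot1100^{|s|}\,m!\Big(\frac{200}N\Big)^m .$$
The Taylor coefficients of $\tau_j$ are linear combinations of constant strings, with scalars independent of $N$.

(c) With $F_j(z)=\sum_pz_p\int_0^1\tau_j(s_p;tz)\,dt$, for every $m\geq 0$,
$$\Big|\frac{\log Z(z)}{N^2}-\sum_{j<m}\frac{F_j(z)}{N^j}\Big|\le12\cdot1100^{D}\,m!\Big(\frac{200}N\Big)^m\sum_p|z_p|.$$

Taking $m=\lfloor N/200\rfloor$ gives an error exponentially small in $N$. Section 4 shows that this accuracy, and the growth $m!$, are optimal up to constants.

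**Corollary 2.** Let $P$ be any noncommutative polynomial, with complex coefficients, in Haar matrices, their inverses, and deterministic matrices of bounded norm. Then $\mathbb E\exp(zN\operatorname{Tr}P)$ has no zeros in a disc about $0$ that is independent of $N$. The cumulants satisfy
$$|\kappa_r(\operatorname{Tr}P)|\le C^r\,r!\,N^{2-r}\qquad\text{for all }r\text{ and }N .$$
If the deterministic matrices and their images under $\dagger$ converge in joint distribution, then the free energy converges uniformly on this disc.

This answers the question in [CGM]. It includes the orthogonal and symplectic HCIZ and BGW integrals.

For lattice Yang–Mills theory, let $E$ be the edge set of a box in $\mathbb Z^d$, $d\ge2$. Write $U_\gamma$ for the holonomy of a loop $\gamma$, and let
$$V=\frac\beta2\sum_{\text{plaquettes }p}(\operatorname{tr}U_p+\operatorname{tr}U_p^{-1}).$$
Let $\operatorname{area}(\gamma)$ be the least number of oriented plaquettes, counted with multiplicity, whose boundaries sum to $\gamma$ as a $1$-chain. Coefficients are taken in $\mathbb Z$ for $U(N)$, in $\mathbb Z/N$ for $SU(N)$, and in $\mathbb Z/2$ otherwise. For a rectangle this is the usual area. Distances are measured in the graph where two edges are adjacent if they share a plaquette.

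**Corollary 3.** There is $\beta_0=\beta_0(d)>0$ such that Theorem 1 applies for all complex $|\beta|\le\beta_0$, all $N$ and all boxes. Moreover,
$$|\langle ss'\rangle-\langle s\rangle\langle s'\rangle|\le6^{|s|+|s'|+1}(|\beta|/\beta_0)^{\operatorname{dist}(s,s')}.$$
Unless $G=SO(N)$ with $N$ odd, every loop $\gamma$ satisfies
$$|\langle\operatorname{tr}U_\gamma\rangle|\le2\cdot6^{|\gamma|}(|\beta|/\beta_0)^{\operatorname{area}(\gamma)}.$$
For $|\beta|<\beta_0$, the infinite-volume limits of the $\langle s\rangle$ exist, are holomorphic in $\beta$, and satisfy the same estimates.

Our $\beta_0$ is not optimised, and is much smaller than the explicit real thresholds of [SZZ, CNS2].

### 1.3 Wishart and Gaussian matrices

Now fix $E$. Let each $\mathfrak m_\nu$ be one of three real vector spaces:

- the real $N_\nu\times N$ matrices, with $N_\nu\le N$, padded by zero rows;
- the real symmetric $N\times N$ matrices;
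- the Hermitian $N\times N$ matrices.

Let $X=(X_\nu)\in\mathfrak m=\bigoplus\mathfrak m_\nu$ have density proportional to $\exp(-\frac N2\sum\operatorname{Tr}X_\nu^*X_\nu)$. In the first case, $X_\nu^TAX_\nu B$ is a compound real Wishart matrix as in [R].

Let $P$ be a polynomial of degree $\Delta\ge4$ in the $X_\nu$ and $X_\nu^T$, with constant letters allowed. Assume its top-degree part $P_\Delta$ is *coercive*: for some $c_0>0$ independent of $N$,
$$\operatorname{Tr}P_\Delta(X)\ge c_0\sum_\nu\operatorname{Tr}(X_\nu^*X_\nu)^{\Delta/2}\qquad(X\in\mathfrak m).$$
The lower-order terms are arbitrary. No convexity or cutoff is assumed. Put $q=(\Delta-2)/2$ and $Z(\lambda)=\mathbb E\exp(-\lambda N\operatorname{Tr}P)$ for $\lambda>0$.

**Theorem 4.** Fix $\pi<\Theta<(\Delta+2)\pi/4$. There are $\varepsilon,C>0$, independent of $N$, such that $Z$ continues analytically, without zeros, to the sector $0<|\lambda|\le\varepsilon$, $|\arg\lambda|\le\Theta$ on the Riemann surface of the logarithm. On this sector, $\mathcal F=N^{-2}\log Z$ satisfies, for all $m,n\ge0$,
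$$\Big|\mathcal F(\lambda)-\sum_{j<m}N^{-j}F_j(\lambda)\Big|\le C^{m+1}m!\,N^{-m},\tag{1}$$
$$\Big|\mathcal F(\lambda)-\sum_{1\le k<n}\frac{\kappa_k(-N\operatorname{Tr}P)}{N^2\,k!}\lambda^k\Big|\le C^{n+1}\Gamma(qn+1)|\lambda|^n.\tag{2}$$
The $F_j$ are power series convergent for $|\lambda|\le\varepsilon$, with coefficients as in Theorem 1(b).

We may take $\Theta>q\pi/2$. By Watson's theorem [Ba], a function satisfying (2) on such a sector is the Borel–Le Roy sum of its asymptotic series. Thus the cumulants computed in [R] determine the interacting integral, with estimates uniform in $N$.

### 1.4 Method

We solve the loop equation at finite $N$ for strings of degree up to $N/100$. The solution is a complex vector field. Integration by parts along it turns the interaction $N^2V$, exactly, into a constant plus an interaction of local size $e^{-cN}$. The latter is handled by an elementary estimate.

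Transport of real matrix measures appears in [Lü, GS, BFG]. Our weights are a variant of the Catalan weights of [Ch], modified to control mergers of traces. Truncations at order proportional to $N$ are used in different ways in [No, CNS1].

In Sections 2–4, $C$ denotes a constant depending only on $D$, which may change from line to line.

## 2. The loop equation up to degree $N/100$

Let $\mathcal P$ be the vector space with the strings as a basis. Strings are formal lists of words, with empty words discarded. Let $\|f\|_1$ be the sum of the moduli of the coefficients of $f$, and let $\pi_0$ be the projection onto constant strings.

Call two variables adjacent if they occur in a common $s_p$. A ball of radius $k$ in this graph has at most $D^{2k}$ elements.

### 2.1 The vector field of a string

Let $\mathfrak g\subset M_N(\mathbb C)$ be the complexified Lie algebra of $G$. Define $Q:M_N(\mathbb C)\to\mathfrak g$ by
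$$Q(A)=A-|\theta|A^\dagger-\eta(\operatorname{tr}A)1 .$$
Here $\theta=1$ for the orthogonal groups, $\theta=-1$ for the symplectic group, and $\theta=0$ otherwise. We set $\eta=1$ for $SU(N)$ and $\eta=0$ otherwise.

The map $H\mapsto Q(AHB)$ has range in $\mathfrak g$, so its traces on $\mathfrak g$ and on $M_N(\mathbb C)$ agree. Computing with matrix units, this trace is
$$N^2\operatorname{tr}A\operatorname{tr}B-\theta N\operatorname{tr}(A^\dagger B)-\eta\operatorname{tr}(AB).\tag{3}$$

For $H\in\mathfrak g$, let $\partial_{\nu,H}$ be the derivation with $U_\nu\mapsto HU_\nu$ and $U_\nu^{-1}\mapsto-U_\nu^{-1}H$. For smooth $\Psi:G^E\to\mathfrak g$, the complex vector field $\xi=\partial_{\nu,\Psi}$ has divergence equal to the trace of $H\mapsto\partial_{\nu,H}\Psi$. Invariance of Haar measure and complex linearity give
$$\mathbb E[\xi f+f\operatorname{div}\xi]=0\qquad(f\in C^1(G^E)).\tag{4}$$

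Each occurrence of $U_\nu^{\sigma'}$ in a word $v$ determines a factorisation $v=AB$. We cut just before the letter if $\sigma'=1$, and just after it if $\sigma'=-1$. This occurrence contributes $\sigma'AHB$ to $\partial_{\nu,H}v$.

Let $s$ be nonconstant, and call its first variable letter $U_\nu^\sigma$ the *root*. Write $s=s'\operatorname{tr}w$, where $w$ contains the root. Rotate $w$ so that the root is first if $\sigma=1$ and last if $\sigma=-1$. Define
$$\xi_s=\sigma s'\,\partial_{\nu,Q(w)}.$$
Summing over the occurrences of the variable $\nu$ in $v$, we get
$$\xi_s\operatorname{tr}v=\sum_{v=AB}\sigma\sigma's'\big[\operatorname{tr}(wBA)-|\theta|\operatorname{tr}(w^\dagger BA)-\eta\operatorname{tr}w\operatorname{tr}v\big].\tag{5}$$
With the Leibniz rule, this defines $\xi_s$ as an operator on $\mathcal P$, independent of $N$. Each occurrence produces at most two strings. Set $\xi_s=0$ for constant $s$, and extend $s\mapsto\xi_s$ linearly.

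For $h\in\mathbb C$, define $K_h$ to be zero on constant strings, and otherwise by
$$-K_hs=\sum_{w=AB}^{\ \prime}\sigma\sigma's'\operatorname{tr}A\operatorname{tr}B-\sum_{w=AB}\sigma\sigma's'\big[\theta h\operatorname{tr}(A^\dagger B)+\eta h^2\operatorname{tr}w\big]+h^2\sigma\partial_{\nu,Q(w)}s'.\tag{6}$$
The primed sum omits the root. The last term is expanded as in (5).

In the primed sum, at most one term has a constant factor $A$ or $B$. Its other factor has the form $U_\nu vU_\nu^{-1}$, and we replace the trace of that factor by $\operatorname{tr}v$. This does not change the function.

The omitted root term would equal $s$. Hence (3) gives the identity of functions
$$N^{-2}\operatorname{div}\xi_g=g-\pi_0g-K_{1/N}\,g\qquad(g\in\mathcal P).\tag{7}$$
The operator $K_h$ introduces no new variables, and increases neither the degree nor the number of letters.

### 2.2 A contraction estimate

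Fix an integer $M\ge1$. Put
$$\omega(0)=1,\qquad\omega(a)=400^{a-1}\phi(a),\qquad\phi(a)=a^{-2}+M^{-1}\quad(a\ge1).$$
Then $\omega$ is increasing and $1\le\omega(a)\le400^a$. Give the string $s=\prod\operatorname{tr}w_i$ the weight $\omega(s)=\prod\omega(|w_i|)$, and let $\|\cdot\|_\omega$ be the weighted $\ell^1$ norm.

**Lemma 5.** If $|h|\le1/(100M)$, then $\|K_hf\|_\omega\le\frac12\|f\|_\omega$ for all $f$ of degree at most $M$.

*Proof.* We have $\sum_{a\le M}\phi(a)\le3$, and $\phi(b)\le4\phi(n)$ when $b\ge n/2$. Hence, for $2\le n\le M$,
$$\sum_{\substack{a+b=n\\a,b\ge1}}\omega(a)\omega(b)\le\frac{24}{400}\omega(n),\qquad\omega(n-2)\le\frac{\omega(n)}{100}.\tag{8}$$
Since $\phi$ is decreasing and at least $1/M$, for $a,b\ge1$ we also have
$$\omega(a+b)\le400M\,\omega(a)\omega(b),\qquad\omega(a+b)\le400^b\omega(a).\tag{9}$$

Consider the three parts of (6).

- In the primed sum, each pair of positive degrees $(a,b)$ with $a+b=|w|$ occurs at most twice. The exceptional term has degrees $|w|-2$ and $0$.
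- The second sum has at most $M$ terms. Each has weight $\omega(s)$ and a coefficient of modulus at most $|h|$.
- The last part has at most $2M$ terms, with coefficients $\pm h^2$. By (9), each has weight at most $400M\omega(s)$.

Therefore
$$\frac{\|K_hs\|_\omega}{\omega(s)}\le\frac{48}{400}+\frac1{100}+M|h|+800M^2|h|^2<\frac12.\qquad\square$$

For a string $s$, define recursively
$$f_0=s,\qquad g_k=\sum_{i\ge0}K_h^if_k,\qquad f_{k+1}=-\xi_{g_k}V.$$
We write $f_k(s)$ and $g_k(s)$ when needed.

**Lemma 6.** Suppose $|s|\le n$, $n\ge1$ and $|h|(n+kD)\le1/100$. Then $f_k$ and $g_k$ are well defined, holomorphic in $h$, and homogeneous of degree $k$ in $z$. Their strings have degree at most $n+kD$, and involve only variables within distance $k$ of those of $s$. With $C_1=4D\cdot400^D$,
$$\|f_k\|_1,\ \|g_k\|_1\le2\cdot400^n(C_1|z|)^k.$$

*Proof.* Take $M=n+kD$. By Lemma 5, each Neumann series converges in a finite-dimensional space, and $\|g_i\|_\omega\le2\|f_i\|_\omega$.

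The root variable of any string $\tilde s$ occurs at most $D$ times in $V$. So (5) and (9) give
$$\|\xi_{\tilde s}V\|_\omega\le2D\cdot400^D|z|\,\omega(\tilde s).$$
This step raises the degree by at most $D$, and adds only variables adjacent to the root. Induction, starting from $\omega(s)\le400^n$, finishes the proof. $\square$

Suppose $g_0,\dots,g_{\ell-1}$ are defined at $h=1/N$, and put $g(t)=\sum_{k<\ell}t^kg_k$. By (7), $N^{-2}\operatorname{div}\xi_{g_k}=f_k-\pi_0g_k$. Summing gives
$$s=\pi_0g(t)+N^{-2}\operatorname{div}\xi_{g(t)}+t\,\xi_{g(t)}V+t^\ell f_\ell.\tag{10}$$

### 2.3 Truncation

Set $h=1/N$ and
$$L=\max\{0,\lfloor N/(100D)\rfloor-1\}.$$
Then $N\le100D(L+2)$, so $N^2\le C^{L+1}$. Apply (10) with $\ell=L$ to each $s_p$, multiply by $z_p$, and sum. We obtain
$$V=c_t+N^{-2}\operatorname{div}\Xi_t+t\,\Xi_tV+t^Lr,\tag{11}$$
where
$$c_t=\sum_pz_p\sum_{k<L}t^k\pi_0g_k(s_p),\qquad r=\sum_pr_p,\quad r_p=z_pf_L(s_p),$$
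$$\Xi_t=\sum_{j=1}^Lt^{j-1}\Xi^{(j)},\qquad\Xi^{(j)}=\sum_pz_p\,\xi_{g_{j-1}(s_p)}.$$
The function $c_t$ is constant on $G^E$. Lemma 6 and the bound on $N^2$ give
$$N^2\|r_p\|_1\le(C|z|)^{L+1}.\tag{12}$$
This also holds when $L=0$, since then $r_p=z_ps_p$.

## 3. Proof of Theorem 1(a)

We need a classical type of estimate for weak interactions, and include its short proof.

**Lemma 7.** Let $\mathcal R=\sum_{\emptyset\ne I\subset E}\mathcal R_I$, where $\mathcal R_I$ is a complex function of $(U_\nu)_{\nu\in I}$. Suppose that
$$\sum_{I\ni\nu}2^{|I|}\|\mathcal R_I\|_\infty\le\frac14\qquad\text{for every }\nu .$$
Then $\mathbb Ee^{\mathcal R}\ne0$. If $f$ depends only on the variables in $S$, then $|\mathbb E[fe^{\mathcal R}]|\le2^{|S|}\|f\|_\infty|\mathbb Ee^{\mathcal R}|$.

*Proof.* Put $Z_\Lambda(f)=\mathbb E[f\exp\sum_{I\subset\Lambda}\mathcal R_I]$. We show by induction on $|\Lambda|$ that $Z_\Lambda(1)\ne0$ and that, for all $S$ and $f$,
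$$|Z_\Lambda(f)|\le2^{|S\cap\Lambda|}\|f\|_\infty|Z_\Lambda(1)|.$$
This is clear for $\Lambda=\emptyset$.

Take $\nu\in\Lambda$ and put $\Lambda'=\Lambda\setminus\{\nu\}$. Expand $\exp\sum_{\nu\in I\subset\Lambda}\mathcal R_I$ in its power series, and apply the induction hypothesis to each term. Since $e^{1/4}-1<1/3$,
$$|Z_\Lambda(f)-Z_{\Lambda'}(f)|\le\tfrac13\,2^{|S\cap\Lambda'|}\|f\|_\infty|Z_{\Lambda'}(1)|.$$
Taking $f=1$ gives $|Z_\Lambda(1)|\ge\frac23|Z_{\Lambda'}(1)|>0$. If $S$ meets $\Lambda$, choose $\nu\in S\cap\Lambda$, and the claim follows from $\frac43\cdot\frac32=2$. Otherwise it follows from independence. $\square$

**Step 1: the transport equation.** A given variable occurs in $g_{j-1}(s_p)$ for at most $D^{2j}$ indices $p$. By (5) and Lemma 6, every string $s$ therefore satisfies
$$\|\Xi^{(j)}s\|_1\le|s|\,(C|z|)^j.\tag{13}$$
The operator $\Xi^{(j)}$ raises the degree by at most $jD$, and adds only variables within distance $2j$.

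For $0\le t\le u\le1$, define
$$\mathcal T_{t,u}f=\sum_{\ell\ge0}(-1)^\ell\int_{t<t_1<\dots<t_\ell<u}\Xi_{t_1}\cdots\Xi_{t_\ell}f\;dt_1\cdots dt_\ell .$$
Let $\mathcal T^{(k)}_{t,u}$ collect the terms $\Xi^{(j_1)}\cdots\Xi^{(j_\ell)}$ with $j_1+\dots+j_\ell=k$. There are at most $2^k$ such compositions of $k$, and the simplex has volume at most $1/\ell!$. For $f$ of degree at most $n$, (13) gives
$$\|\mathcal T^{(k)}_{t,u}f\|_1\le(2C|z|)^k\sum_\ell\frac{(n+kD)^\ell}{\ell!}\|f\|_1= e^n(2Ce^D|z|)^k\|f\|_1.\tag{14}$$
Also, $\mathcal T^{(k)}_{t,u}f$ has degree at most $n+kD$, and its variables lie within distance $2k$ of those of $f$.

The first derivatives of a string are bounded by a multiple of its degree. So, for $|z|$ small in terms of $D$, the series converges in $C^1$ jointly in $t$ and $U$. It satisfies
$$\partial_t\mathcal T_{t,u}f=\Xi_t\mathcal T_{t,u}f,\qquad\mathcal T_{u,u}f=f.$$

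**Step 2: an exact identity.** Put
$$y_t=\mathcal T_{t,1}s,\qquad\mathcal R_t=N^2\int_t^1u^L\,\mathcal T_{t,u}r\,du,\qquad\Phi_t=y_te^{\mathcal R_t}.$$
Then $\Phi_1=s$. Since $\Xi_t$ is a derivation, $\partial_t\Phi_t=\Xi_t\Phi_t-N^2t^Lr\,\Phi_t$. By (11) and then (4),
$$\frac d{dt}\mathbb E[e^{N^2tV}\Phi_t]=\mathbb E\big[(N^2c_t+\operatorname{div}\Xi_t+\Xi_t)(e^{N^2tV}\Phi_t)\big]=N^2c_t\,\mathbb E[e^{N^2tV}\Phi_t].$$
Consequently,
$$\mathbb E[s\,e^{N^2V}]=\exp\Big(N^2\int_0^1c_t\,dt\Big)\,\mathbb E[y_0e^{\mathcal R_0}].\tag{15}$$
For $s=1$ we have $y_0=1$.

**Step 3: the remaining interaction is weak.** Decompose $\mathcal R_0$ into the pieces
$$N^2\int_0^1u^L\,\mathcal T^{(k)}_{0,u}r_p\,du,$$
and put $l=k+L+1$. By (12) and (14), this piece has $\ell^1$ norm at most $(C|z|)^l$. Its degree is at most $lD$, and its variables lie within distance $2l$ of those of $s_p$. For fixed $l$, a given variable thus occurs in at most $D^{4l+1}$ pieces.

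Group the strings in $\mathcal R_0$ by their sets of variables. Constant strings contribute only a nonzero factor to (15). For the others, the sum in Lemma 7 is at most
$$\sum_{l\ge1}D^{4l+1}\,2^{lD}(C|z|)^l.$$
This is at most $1/4$ for $|z|\le\varepsilon_1(D)$. Lemma 7 and (15) then give $Z(z)\ne0$. After decreasing $\varepsilon_1$, they also give, with $n=|s|$,
$$|\langle s\rangle_z|\le\sum_{k\ge0}2^{n+kD}e^n(C|z|)^k\le2\cdot6^n.\qquad\square$$

## 4. The genus expansion and its consequences

**Proof of Theorem 1(b) and (c).** Constant strings are trivial, so let $n=|s|\ge1$. Write $\langle s\rangle_{tz}=\sum_k\mu_kt^k$, and put
$$M_k=n+kD,\qquad A_k=2\cdot400^n(C_2|z|)^k,\qquad C_2=\max(C_1,1/\varepsilon_1).$$
Part (a) and Cauchy's estimate give $|\mu_k|\le A_k$ for every $N$.

Suppose $N\ge100M_k$. Integrate (10), with $\ell=k+1$, against $e^{N^2tV}$. The two vector field terms cancel by (4). Comparing coefficients of $t^k$ gives
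$$\mu_k=\pi_0g_k\big|_{h=1/N}.$$

Expand $\pi_0g_k=\sum_ja_{k,j}h^j$. Lemma 6 and Cauchy's estimate in $h$ give $\|a_{k,j}\|_1\le A_k(100M_k)^j$. We claim that for all $N$ and $m$,
$$\Big|\mu_k-\sum_{j<m}a_{k,j}N^{-j}\Big|\le3A_kx^m,\qquad x=\frac{200M_k}N.\tag{16}$$
If $x\le1$, the left side is at most $A_k\sum_{j\ge m}(x/2)^j$. If $x>1$, it is at most $A_k+A_k\sum_{j<m}(x/2)^j$. Both are at most $3A_kx^m$.

Choose $\varepsilon(D)=1/(2C_2e^D)$ and set $\tau_j=\sum_ka_{k,j}$. Since $M_k^j\le j!\,e^{M_k}$, each $\tau_j$ converges in $\ell^1$, uniformly for $|z|\le\varepsilon(D)$. The same inequality lets us sum (16) over $k$. As $400e<1100$, this proves (b).

Part (c) follows from
$$N^{-2}\log Z(z)=\sum_pz_p\int_0^1\langle s_p\rangle_{tz}\,dt.\qquad\square$$

**Proof of Corollary 2.** Rescale the deterministic matrices to have norm at most $1$, and factor out the terms of degree $0$. The remaining monomials form a $D$-local family for some $D$. By Theorem 1, $N^{-2}\log Z$ is holomorphic and uniformly bounded on a fixed disc. Cauchy's estimate gives the cumulant bound.

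The free energy equals $F_0+O(1/N)$. Here $F_0$ is an $\ell^1$-convergent series of constant strings, with scalars independent of $N$. Dominated convergence gives the last assertion. $\square$

**Proof of Corollary 3.** The plaquette family is $4d$-local. Take $\beta_0=\varepsilon(4d)$.

The coefficient of $\beta^k$ in $\langle ss'\rangle-\langle s\rangle\langle s'\rangle$ is a linear combination of joint Haar cumulants of $s$, $s'$ and $k$ plaquettes. If $k<\operatorname{dist}(s,s')$, these variables split into two independent families, and the cumulants vanish. Theorem 1(a) and the Schwarz lemma give the first bound.

Multiplying each $U_\nu$ by an arbitrary central element of $G$ shows that $\mathbb E[V^k\operatorname{tr}U_\gamma]=0$ for $k<\operatorname{area}(\gamma)$. So $\langle\operatorname{tr}U_\gamma\rangle$ vanishes to that order at $\beta=0$, and the Schwarz lemma gives the area law.

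Finally, each Taylor coefficient of $\langle s\rangle$ and of $\tau_j(s;\cdot)$ is independent of the box once the box is large enough. The uniform bounds therefore give convergence, and pass to the limit. $\square$

**Optimality.** Take $G=U(N)$ and $V=z(\operatorname{tr}U+\operatorname{tr}U^{-1})$. By Schur–Weyl duality, $\mathbb E|\operatorname{Tr}U|^{2k}$ equals $k!$ for $k\le N$, and equals $(N+1)!-1$ for $k=N+1$. Hence
$$N^{-2}\log Z=z^2-\frac{N^{2N}}{((N+1)!)^2}z^{2N+2}+\cdots .$$
Thus $F_0=z^2$ and $F_j=0$ for $j\ge1$. By Cauchy's estimate, the maximal error on $|z|=\varepsilon$ is at least $\varepsilon^{2N+2}/4$. So exponential accuracy cannot be improved. Taking $m=N$ shows that $m!$ in (c) cannot be replaced by any $b_m$ with $b_m^{1/m}=o(m)$.

## 5. Proof of Theorem 4

The matrices are now unbounded, and the vector field is small only on a ball. We use its flow to deform the contour inside the ball, and we rotate the singular values that lie outside it.

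Discard the terms of $P$ of degree $0$, and write $V=-\lambda\operatorname{tr}P=\sum z_ps_p$. This family is $D$-local for some $D$. Constants $C,c>0$ now depend only on $P$, $c_0$ and $\Theta$.

Extend the inner product $(\cdot,\cdot)$ of $\mathfrak m$ complex bilinearly to $\mathfrak m_{\mathbb C}\subset M_N(\mathbb C)^E$. Let $\|X\|$ be the largest operator norm of the $X_\nu$. Norms of differentials refer to the Hilbert–Schmidt norm. Put
$$\rho_0(X)=e^{-N(X,X)/2},\qquad\rho=\rho_0e^{N^2V},$$
and normalise $dX$ so that $\int_{\mathfrak m}\rho_0\,dX=1$.

### 5.1 The Gaussian loop equation

Define $Q_\nu(v)\in(\mathfrak m_\nu)_{\mathbb C}$ by $(H,Q_\nu(v))=\operatorname{Tr}(Hv)$ for $H\in\mathfrak m_\nu$. In the three cases, $Q_\nu(v)$ is $\Pi v^T$, $(v+v^T)/2$ and $v$. Here $\Pi$ is the projection onto the first $N_\nu$ coordinates, which we add to the constant letters.

After a transposition and a rotation, a nonconstant string has the form $s=s'\operatorname{tr}(X_\nu v)$. Let $\xi_s$ be the vector field $-s'Q_\nu(v)$ in the $\nu$-th coordinate. Let $\operatorname{div}_0$ be the Euclidean divergence, and put
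$$\operatorname{div}\xi=\operatorname{div}_0\xi-N(X,\xi).$$
Since $-N(X,\xi_s)=N^2s$, identity (7) holds with $K_{1/N}s=-N^{-2}\operatorname{div}_0\xi_s$.

The maps $H\mapsto AHB$ and $H\mapsto AH^TB$ have traces $\operatorname{Tr}A\operatorname{Tr}B$ and $\operatorname{Tr}(A^TB)$. So $K_hs$ consists of the following terms, each with a numerical coefficient of modulus at most $1$:

- at most one splitting of the root trace into degrees $(a,b)$, for each $a,b\ge0$ with $a+b=|v|-1$;
- at most $|s|$ terms with a factor $h$, which lower the degree of the root trace by $2$;
- at most $2|s|$ terms with a factor $h^2$, which merge traces of degrees $a,b\ge1$ into one of degree $a+b-2$.

By (8), the splittings have total weight at most $\frac3{100}\omega(s)$. Since $\omega$ is increasing, the other estimates in Lemmas 5 and 6 are unchanged. Both lemmas and (10)–(12) therefore hold. In addition, $f_{j-1}(s_p)$ and $g_{j-1}(s_p)$ now have degree at most $j(\Delta-2)+2$.

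### 5.2 Transport on a ball

Let $\delta>0$ be small, and put
$$R=(\delta/|\lambda|)^{1/(\Delta-2)}.$$
We choose $\delta$ first, and then $\varepsilon$, so that $R$ is as large as needed. Until Section 5.4, the constants do not depend on $\delta$.

Let $s$ have degree $n$, and let $u\ge1$. On $\{\|X\|\le u\}\subset\mathfrak m_{\mathbb C}$ we have
$$\|\xi_s\|\le u^{n-1},\qquad\|d\xi_s\|\le nu^{n-2}.$$
For the terms where a trace factor is differentiated, use $|\operatorname{tr}(AH)|\le N^{-1/2}\|A\|\|H\|_{HS}$ and $\|B\|_{HS}\le N^{1/2}\|B\|$.

Now let $1\le u\le R$ and $\|X\|\le2u$. Summing these bounds with Lemma 6, and using (12), gives
$$\|\Xi_t\|\le C\delta u,\qquad\|d\Xi_t\|\le C\delta,\qquad N^2|r|\le u^2(C|\lambda|u^{\Delta-2})^{L+1}.$$

For $\|Y\|\le R$, put $u=\max(1,\|Y\|)$ and solve $\partial_tT_t=-\Xi_t(T_t)$ with $T_0(Y)=Y$. For small $\delta$ the solution exists up to time $1$, and $T=T_1$ satisfies
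$$\|T(Y)-Y\|\le u/10,\qquad\|dT(Y)-1\|\le1/2.\tag{17}$$

By Liouville's formula and (11), the logarithmic $t$-derivative of $(\rho_0e^{N^2tV})(T_t)\det dT_t$ is
$$(N^2V-N^2t\,\Xi_tV-\operatorname{div}\Xi_t)(T_t)=N^2\big(c_t+t^Lr(T_t)\big).$$
Put $\bar c(\lambda)=\int_0^1c_t\,dt$, a polynomial in $\lambda$. Then
$$\rho(T(Y))\det dT(Y)=\rho_0(Y)\,e^{N^2\bar c(\lambda)+\mathcal R(Y)},\tag{18}$$
where
$$|\mathcal R(Y)|\le\min\{C\delta u^2,\ C2^{-L}|\lambda|u^\Delta\}.$$

### 5.3 The global contour

Put $\alpha=-(\arg\lambda)/(\Delta+2)$ and $a=\min\{\frac12,\cos\frac{2\Theta}{\Delta+2}\}>0$. Then
$$|\alpha|<\pi/4,\qquad\cos2\alpha\ge a,\qquad\operatorname{Re}(\lambda e^{i\Delta\alpha})\ge a|\lambda|.$$
By coercivity and rotation of the contour, the analytic continuation of $Z$ is $\int_{e^{i\alpha}\mathfrak m}\rho\,dX$.

For $X\in\mathfrak m$, obtain $Y\in\mathfrak m$ by lowering to $R$ every singular value larger than $R$. Put $W=X-Y$. The map $X\mapsto Y$ is the nearest-point projection onto a convex set, so both $Y$ and $W$ are $1$-Lipschitz. Define
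$$\Phi(X)=T(Y)+e^{i\alpha}W.$$

The map $\Phi-e^{i\alpha}\mathrm{id}$ is bounded and Lipschitz. The holomorphic form $\rho\,dX$ is closed, and decays faster than exponentially within bounded distance of $e^{i\alpha}\mathfrak m$. Apply Stokes' theorem to the linear homotopy from $e^{i\alpha}\mathrm{id}$ to a mollification of $\Phi$, and pass to the limit by dominated convergence. This gives
$$Z(\lambda)=\int_{\mathfrak m}\rho(\Phi)\det d\Phi\,dX=e^{N^2\bar c(\lambda)}\sum_{k\ge0}I_k.\tag{19}$$
Here $e^{N^2\bar c}I_k$ is the integral over those $X$ with exactly $k$ singular values larger than $R$, counted over all the $X_\nu$.

**A moment bound.** Let $S_k(X)^2$ be the sum of the $k$ largest squared singular values. The function $S_k$ is $1$-Lipschitz, and $\mathbb ES_k\le\sqrt k\,\mathbb E\|X\|\le C\sqrt k$. Gaussian concentration gives $\mathbb P(S_k>\mathbb ES_k+v)\le e^{-Nv^2/2}$. Since $S_k^2\le(1+a)(S_k-\mathbb ES_k)_+^2+Ck$, we obtain
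$$\mathbb E\exp\big((1-a)NS_k^2/2\big)\le e^{CNk}.\tag{20}$$

**The main term.** By (20) with $k=1$, Jensen's inequality gives $\mathbb Ee^{\|X\|^2/4}\le C$. For large $R$, Markov's inequality gives $\mathbb P(\|X\|>R)\le e^{-NR^2/8}$. By (18), $I_0=\mathbb E[e^{\mathcal R(X)};\|X\|\le R]$. Hence
$$|I_0-1|\le C2^{-L}|\lambda|+e^{-NR^2/8}.\tag{21}$$

**The terms $k\ge1$.** Put $B=T(Y)$, and let $\sigma_1,\dots,\sigma_k$ be the nonzero singular values of $W$. Then
$$(X,X)-(Y,Y)=\sum_i(2R\sigma_i+\sigma_i^2)=S_k^2-kR^2.$$
We compare the integrand in (19) with (18), one factor at a time.

*The Jacobian.* For almost every $X$, the ranks of the $W_\nu$ are locally constant. So $dW$ takes values in the tangent space of a fixed-rank manifold of real dimension at most $4Nk$. Moreover,
$$d\Phi=dT\,\big[1+(e^{i\alpha}(dT)^{-1}-1)\,dW\big].$$
By (17), the bracket is the identity plus an operator of norm at most $3$ and rank at most $4Nk$. Thus $|\det d\Phi|\le4^{4Nk}|\det dT(Y)|$.

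*The Gaussian factor.* We have $(Y,W)=R\sum\sigma_i$ and $|(B-Y,W)|\le\frac R{10}\sum\sigma_i$. Therefore
$$\operatorname{Re}[(\Phi,\Phi)-(B,B)]\ge2\big(\cos\alpha-\tfrac1{10}\big)R\sum\sigma_i+a\sum\sigma_i^2\ge a(S_k^2-kR^2).$$

*The interaction.* Expand $P(B+e^{i\alpha}W)$. By Hölder's inequality, a term with $j$ factors $W$, where $1\le j<\Delta$, has trace bounded by $CR^{\Delta-j}\sum\sigma_i^j$. Coercivity then gives
$$\operatorname{Re}\big(\lambda\operatorname{Tr}[P(\Phi)-P(B)]\big)\ge|\lambda|\sum_{i=1}^k\Big(ac_0\sigma_i^\Delta-C\sum_{j=1}^{\Delta-1}R^{\Delta-j}\sigma_i^j\Big)\ge-C|\lambda|kR^\Delta=-C\delta kR^2.$$

Combining these three bounds with (18) and (20), we get
$$|I_k|\le e^{CNk+C\delta NkR^2}\;\mathbb E\,e^{(1-a)N(S_k^2-kR^2)/2}\le e^{-NkR^2/8},\tag{22}$$
once $\delta$ is small and $R$ is large.

### 5.4 Conclusion

Fix $\delta$. By (21) and (22), $|\sum_kI_k-1|\le1/2$ for all $N$ when $\varepsilon$ is small. So $Z\ne0$, and
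$$\mathcal F=\bar c+N^{-2}\operatorname{Log}\sum_kI_k=\bar c+O(e^{-cN}).\tag{23}$$
By Lemma 6, $\bar c$ is uniformly bounded, and hence so is $\mathcal F$.

**Proof of (1).** We have
$$\bar c=\sum_pz_p\sum_{k<L}\frac{\pi_0g_k(s_p)}{k+1}.$$
For each $p$, take $n=D$, and put $\mu_k=\pi_0g_k(s_p)$ for $k<L$ and $\mu_k=0$ otherwise. The inequality $N\ge200M_k$ implies $k<L$, so the proof of (16) applies to these $\mu_k$. Summing gives (1) for $\bar c$, with
$$F_j=\sum_pz_p\sum_{k\ge0}\frac{a_{k,j}(s_p)}{k+1}.$$
Since $e^{-cN}\le m!\,(cN)^{-m}$, (23) gives (1) for $\mathcal F$.

**Proof of (2).** We use the Cauchy–Heine argument. Carry out the construction above for a slightly larger angle $\Theta'>\Theta$.

Both $\bar c$ and $I_0$ depend only on $\lambda$ as a complex number, and not on the choice of its argument. Since $R^2=(\delta/|\lambda|)^{1/q}$, (22) and (23) give
$$|\mathcal F(\zeta)-\mathcal F(\zeta e^{2\pi i})|\le C\exp(-c|\zeta|^{-1/q})\tag{24}$$
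whenever both points lie in the larger sector.

Let $|\lambda|\le\varepsilon/2$ and $|\arg\lambda|\le\Theta$. Choose an interval $[\psi,\psi+2\pi]\subset[-\Theta',\Theta']$ containing $\arg\lambda$ at distance at least $c$ from its ends. Since $\mathcal F$ is bounded, Cauchy's formula on the slit disc reads
$$2\pi i\,\mathcal F(\lambda)=\int_{\substack{|\zeta|=\varepsilon\\ \psi\le\arg\zeta\le\psi+2\pi}}\frac{\mathcal F(\zeta)\,d\zeta}{\zeta-\lambda}+\int_0^{\varepsilon e^{i\psi}}\frac{\mathcal F(\zeta)-\mathcal F(\zeta e^{2\pi i})}{\zeta-\lambda}\,d\zeta .$$
On both paths, $|\zeta-\lambda|\ge c|\zeta|$. Insert
$$\frac1{\zeta-\lambda}=\sum_{k<n}\frac{\lambda^k}{\zeta^{k+1}}+\frac{\lambda^n}{\zeta^n(\zeta-\lambda)}.$$
By (24), $\mathcal F$ equals a polynomial of degree less than $n$, plus a remainder of modulus at most
$$C|\lambda|^n\Big(\varepsilon^{-n}+\int_0^\varepsilon e^{-cx^{-1/q}}x^{-n-1}dx\Big)\le C^{n+1}\Gamma(qn+1)|\lambda|^n.$$

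Asymptotic expansions are unique on overlapping sectors, so the coefficients do not depend on $\psi$. For fixed $N$, $\operatorname{Re}\operatorname{Tr}P$ is bounded below, so $Z$ is smooth on $[0,\infty)$. Letting $\lambda\downarrow0$ identifies the coefficients with the cumulants in (2). Replacing $\varepsilon$ by $\varepsilon/2$ completes the proof. $\square$
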